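\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{tikz-cd}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newcommand{\V}[1]{\mathbf{#1Vect}}
\newcommand{\Vect}{\mathbf{Vect}}
\newcommand{\sVect}{\mathbf{sVect}}
\newcommand{\Rep}{\mathbf{Rep}}
\newcommand{\one}{\mathbf 1}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\rB}{\mathrm B}
\newcommand{\sB}{\mathscr B}
\newcommand{\sC}{\mathscr C}
\newcommand{\sD}{\mathscr D}
\newcommand{\sM}{\mathscr M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fS}{\mathfrak S}
\newcommand{\bE}{\mathbf E}
\newcommand{\bM}{\mathbf M}
\newcommand{\bN}{\mathbf N}
\newcommand{\bR}{\mathbf R}
\newcommand{\bU}{\mathbf U}
\newcommand{\bV}{\mathbf V}
\newcommand{\Aut}{\mathscr{A}ut}
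\newcommand{\BrPic}{\mathscr{B}r\mathscr{P}ic}
\newcommand{\Witt}{\mathcal{W}itt}
\newcommand{\red}{\mathrm{red}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator*{\colim}{colim}

\theoremstyle{definition}
\newtheorem{Definition}{Definition}[subsection]
\newtheorem{Example}[Definition]{Example}
\theoremstyle{plain}
\newtheorem{Theorem}[Definition]{Theorem}
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Lemma}[Definition]{Lemma}
\newtheorem{Corollary}[Definition]{Corollary}
\newtheorem{MainTheorem}{Theorem}
\renewcommand{\theMainTheorem}{\Alph{MainTheorem}}
\theoremstyle{remark}
\newtheorem{Remark}[Definition]{Remark}

\title{The Classification of Fusion 3-Categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

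\begin{abstract}
\noindent
We classify fusion 3-categories, which describe the finite symmetries of (3+1)d quantum field theories. Each of them is obtained canonically by gauging a finite group in a category of duality defects, that is, in a group-graded extension of an invertible 1-form symmetry, possibly anomalous and possibly accompanied by a fermion line. More precisely, we identify the space of all fusion 3-categories with a space of commutative squares, whose entries are two finite groupoids, the automorphisms of a braided strongly fusion 2-category, and its Brauer--Picard space. The argument works in every dimension $n\geq 3$. It shows that every fusion $n$-category is Morita equivalent to an iterated graded extension of $n$-vector spaces or super $n$-vector spaces, and that the rigid and the separable definitions of a fusion $n$-category agree. We then classify the fusion 3-categories equipped with a fiber functor in terms of exact factorizations of finite groups. This produces a symmetry in (3+1)d that is anomaly-free and yet intrinsically non-invertible.
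\end{abstract}

\tableofcontents

\section{Introduction}

The finite symmetries of a quantum field theory in $n+1$ spacetime dimensions, invertible or not, are described by a fusion $n$-category. For $n=1$ a classification is considered out of reach. For $n=2$ one was obtained in \cite{DHJ}, in terms of braided fusion 1-categories and group cohomology. The case $n=3$, which is that of (3+1)d theories, has mostly been approached through examples. There are the linearizations of finite higher groups, and the categories obtained from them by gauging \cite{BBFP}. There are also the duality defects of \cite{CCHLS,KOZ}, produced by gauging a 1-form symmetry in half of spacetime. Bhardwaj, D\'ecoppet, Sch\"afer-Nameki and Yu \cite{BDSY} identified the categories behind these defects. They are group-graded extensions of $\V{3}(A[1])$, where $A$ is a finite abelian group, and they are governed by the Brauer--Picard space of that category.

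In this paper we prove that there is no other source of finite symmetries in (3+1)d. Once the 1-form symmetry is allowed to have an anomaly and a fermion line, every fusion 3-category arises from duality defects by gauging one finite group. This presentation is unique, so it yields a classification. We use it to determine which symmetries are anomaly-free.

\subsubsection*{Mathematical Content}

A fusion 2-category $\fB$ is \emph{strongly fusion} if $\Omega\fB$ is $\Vect$ (the bosonic case) or $\sVect$ (the fermionic case). The braided ones are classified by cohomological data. In the bosonic case they are the categories $\V{2}^b(A)$, with $A$ finite abelian and $b\in H^5(K(A,2);\C^\times)$, and $\Sigma\V{2}^b(A)$ is the 1-form symmetry $A$ with anomaly $b$. In the fermionic case, cohomology is replaced by twisted supercohomology \cite{DY2}.

\begin{MainTheorem}\label{thm:A}
Fusion 3-categories are classified by a braided strongly fusion 2-category $\fB$, a homomorphism of finite groups $K\to G$, not necessarily injective, and a square
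\begin{equation}\label{eq:introsquare}
\begin{tikzcd}
\rB K\arrow[r,"\rho"]\arrow[d] & \rB\Aut^{br}(\fB)\arrow[d]\\
\rB G\arrow[r,"c"] & \rB\BrPic(\Sigma\fB)
\end{tikzcd}
\end{equation}
with a chosen homotopy making it commute. The map $c$ defines a $G$-graded extension of $\Sigma\fB$, and the fusion 3-category is obtained by gauging $K$ in this extension. Its Morita class is classified by the bottom row.
\end{MainTheorem}

The precise statement is an equivalence of spaces (Theorem \ref{thm:main}). The spaces in the right column are described in section \ref{sec:BrPic}. In the bosonic case they are built from finite groups, $\C^\times$ and the Witt group of non-degenerate braided fusion 1-categories. In contrast with the case of fusion 2-categories, non-pointed braided fusion 1-categories enter only through their Witt classes. Theorem \ref{thm:main} holds for all $n\geq3$, and we also obtain the following.

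\begin{MainTheorem}\label{thm:B}
Let $n\geq 3$. Every rigid monoidal separable $n$-category with simple unit is a fusion $n$-category in the sense of \cite{JF}. Every fusion $n$-category is Morita equivalent to a fusion $n$-category $\sD$ such that $\Omega^{n-1}\sD$ is $\Vect$ or $\sVect$, and $\Omega^k\sD$ is a faithfully graded extension of $\Sigma\Omega^{k+1}\sD$ by a finite group for all $0\leq k\leq n-2$.
\end{MainTheorem}

The first assertion settles the comparison of definitions left open in \cite[Section 3.2]{BDSY}. The second says that all fusion $n$-categories with $n\geq3$ are weakly group-theoretical, in a higher sense.

A symmetry is anomaly-free if it has a fiber functor, that is, a monoidal functor to $\V{3}$. For fusion 1-categories, pairs of a category and a fiber functor are the same as semisimple Hopf algebras, which have not been classified. In our dimension the problem can be solved.

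\begin{MainTheorem}\label{thm:C}
Fusion 3-categories equipped with a fiber functor are classified by an exact factorization $G=KK'$ of a finite group, a finite abelian group $A$, a pointed map $\rB G\to\rB\BrPic(\V{3}(A[1]))$, and pointed lifts of its restrictions to $\rB K$ and $\rB K'$ to $\rB\Aut^{br}(\V{2}(A))$ and $\rB\Aut^{br}(\V{2}(\widehat A))$ respectively.
\end{MainTheorem}

Every fusion 2-category is Morita equivalent to a connected one \cite{D}, and every fusion 2-category with a fiber functor is group-theoretical \cite{DY1}. Both statements fail one dimension higher, and they fail simultaneously.

\begin{MainTheorem}\label{thm:D}
There is a fusion 3-category that has a fiber functor, and is not Morita equivalent to any fusion 3-category in which every connected component contains an invertible object. It is obtained by gauging $\Z/3$ in a $\Z/12$-graded extension of $\V{3}((\Z/11)^2[1])$.
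\end{MainTheorem}

Several of the ideas that we use have appeared before. Removing line operators by gauging goes back to \cite{LKW}, and was used in \cite{JF,JFY2} to study topological orders in (3+1)d and (4+1)d. Our Lemma \ref{lem:sphere} is an algebraic form, valid in all dimensions, of the argument by which Johnson-Freyd and Yu showed that strongly fusion 2-categories are grouplike \cite{JFY1}. Proposition \ref{prop:connected} is a relative of \cite[Theorem 5]{JF}. The shape of \eqref{eq:introsquare} is modelled on the squares of \cite{DHJ}, although the proof there is different and rests on the Morita connectedness just mentioned. Connected fusion 3-categories are the same as braided fusion 2-categories, which were studied by de-equivariantization in \cite{DY2}. Johnson-Freyd and Reutter have announced a general Galois theory of semisimple higher categories, of which we make no use.

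On the physical side, the closest work is that of Putrov and Radhakrishnan \cite{PR}. Using the SymTFT, they argue that a (3+1)d symmetry without topological lines is graded by a group, and they relate a general symmetry to this case by a gauging interface. They also give a necessary condition for the absence of an anomaly, and conclude that anomaly-free symmetries without lines are not intrinsically non-invertible. Our results prove the corresponding categorical statements and complete them to classifications. Theorem \ref{thm:D} shows that the hypothesis on lines cannot be dropped. Anomalies of duality defects were analysed earlier in \cite{ABCGR,CHZ}, and the example in Theorem \ref{thm:D} is in the spirit of Nikshych's non-group-theoretical Hopf algebras \cite{N}.

\subsubsection*{Structure}

Section \ref{sec:physics} explains the proof in physical terms. In section \ref{sec:setting}, we list the facts about higher categories on which we rely, prove our two main tools, and compare the two definitions of a fusion $n$-category. Section \ref{sec:classification} contains the classification. In section \ref{sec:anomalies}, we treat fiber functors and intrinsic non-invertibility. Section \ref{sec:outlook} lists what remains open.

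\section{Physical Context and Motivation}\label{sec:physics}

Nothing in this section is used in the proofs. A fusion 3-category $\sC$ is the category of defects on a topological boundary of a (4+1)d theory, its SymTFT. We simplify this system in two steps.

First, the topological lines of the SymTFT form a symmetric fusion 1-category, whose bosonic part is $\Rep(G)$ for a finite group $G$. Condensing these lines presents the SymTFT as the $G$-gauging of a theory with no bosonic lines. Second, the lines on the boundary also form a symmetric fusion 1-category, with bosonic part $\Rep(K)$, and they can be condensed as well. This is where $n\geq3$ is needed: on a (2+1)d boundary, lines can braid non-trivially. Bringing bulk lines to the boundary gives a homomorphism $K\to G$.

What is left is a bulk and a boundary without bosonic lines, and such a system is very constrained. Consider two parallel codimension-1 defects. A local operator on their product that does not come from the factors must be a line stretched between them. If there are no bosonic lines, the product of simple defects is therefore simple. We apply this observation to a slab of the bulk between two simple boundaries. It says that the slab has no local operators other than scalars, so that all the interfaces between the two boundaries are condensation descendants of one another. In particular, the boundary symmetry is generated by its surface operators, and these form a braided strongly fusion 2-category $\fB$.

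The square \eqref{eq:introsquare} records how to undo the two steps. Its bottom row is the action of $G$ on the bulk, and the rest is an extension to the boundary of the induced action of $K$. If $K$ is trivial, the ends of the $G$-defects on the boundary are duality defects. A fiber functor is a second boundary for which the slab is the trivial theory, and this is the origin of the factorization in Theorem \ref{thm:C}.

\section{Higher Categorical Setting}\label{sec:setting}

\subsection{Separable Higher Categories}

We work over $\C$, in the theory of Cauchy complete linear weak $n$-categories introduced in \cite{GJF} and developed in \cite{JF,KZ}. This is also the setting of \cite{BDSY}. As in those papers, we do not fix a model, and we adopt the standing assumptions of \cite{GJF} on colimits of enriched higher categories, which are discussed in the introduction of \cite{JF}. We do not use extension theory, the cobordism hypothesis, or the unitality assumption of \cite[Section 3.1]{BDSY}. Functors are linear unless their source is a groupoid. The \emph{space} of objects of a given kind is the $\infty$-groupoid that they form.

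For an object $x$ of an $n$-category $\bV$, let $\Omega^0_x$ be $\bV$ pointed by $\one=x$, and let $\Omega^{j+1}_x$ be the category of endomorphisms of the object $\one$ of $\Omega^j_x$, pointed by the identity. Thus $\Omega^j_x$ is an $E_j$-monoidal $(n-j)$-category. For a 1-morphism $f$, we compute $\Omega^j_f$ in the $\Hom$-category that contains $f$. An object is \emph{simple} if $\Omega^n_x=\C$. We write $f^R$ for a right adjoint, $\bV^\times$ for the space of invertible objects of a monoidal category, and $\Inv(\bV)=\pi_0(\bV^\times)$.

As usual, $\Sigma$ is the Cauchy completion of the delooping, and $\V{(n+1)}=\Sigma^n\Vect$. A \emph{separable} $n$-category is an object of $\V{(n+1)}$, viewed as an $n$-category through $\Hom(\one,-)$. A \emph{fusion} $n$-category is a monoidal $n$-category $\sC$ with simple unit such that $\Sigma\sC$ is separable. Two of them are Morita equivalent if their suspensions are equivalent. We call an $n$-category \emph{locally separable} if it is Cauchy complete, its $\Hom$-categories are separable, and its 1-morphisms have both adjoints. The following facts are taken from \cite{GJF}, \cite[Section II]{JF} and \cite[Sections 2.4 and 3]{KZ}.

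\begin{enumerate}[label=(F\arabic*)]
\item A functor to a Cauchy complete category $\bV$ extends uniquely to the Cauchy completion of its source. In particular, the space of functors $\Sigma^k\mathcal A\to\bV$ is the space of pairs consisting of an object $x$ and an $E_k$-monoidal functor $\mathcal A\to\Omega^k_x$.
\item Separable $n$-categories form a full subcategory $\V{(n+1)}$ of the Cauchy complete ones, closed under direct sums and condensates. It is itself separable, and it is symmetric monoidal with duals given by opposite categories. A separable $n$-category is locally separable, so all its $k$-morphisms with $k<n$ have adjoints. In particular, functors between separable $n$-categories have both adjoints, and those with values in $\V{n}$ are representable.
\item An object $x$ of a separable $n$-category is a finite sum of simple objects, indexed by the minimal idempotents of $\Omega^n_x$. A non-zero morphism to a simple object extends to a condensation. Hence a separable $n$-category $\bV$ is the sum of a finite set $\pi_0\bV$ of connected components. The connected ones are the simple objects of $\V{(n+1)}$, and each is equivalent to $\Sigma\End(x)$ for any of its non-zero objects $x$.
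\item If $\sC$ is a rigid monoidal separable $n$-category, then $\Sigma\sC$ is locally separable, and its endofunctors form a full subcategory of the $\sC$-bimodules. In particular $\Omega\End(\Sigma\sC)=\cZ(\sC)$, and for $\sC$ fusion $\Aut(\Sigma\sC)=\BrPic(\sC)$. The suspension of a braided fusion category is rigid.
\end{enumerate}

By (F1)--(F3), the space of fusion $n$-categories is the space of pairs $(\bM,x)$, where $\bM$ is a simple object of $\V{(n+2)}$ and $x$ is a simple object of $\bM$. We also need Deligne's theorem \cite{De,DGNO} in the following form. A \emph{finite groupoid} is a 1-type with finitely many components and finite fundamental groups.

\begin{enumerate}[label=(F\arabic*),resume]
\item A symmetric fusion 1-category $\cE$ has a largest Tannakian subcategory $\cE_+$, consisting of the objects that its super fiber functor sends to even spaces. We have $\cE_+=\Vect$ if and only if $\cE$ is $\Vect$ or $\sVect$. The assignment $X\mapsto\Rep(X)$ is an equivalence from the space of connected finite groupoids to the space of Tannakian fusion 1-categories.
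\end{enumerate}

\begin{Definition}
Let $\bV$ be a locally separable $n$-category with $n\geq4$. The symmetric multifusion 1-category $\Omega^{n-1}_x$ is the category of \emph{lines} of the object $x$. We say that $x$ is \emph{reduced} if its category of lines is $\Vect$ or $\sVect$, and we write $\bV^{\red}$ for the space of reduced objects. A fusion category, or a braided fusion category, is reduced if its 1-categorical loop category is $\Vect$ or $\sVect$.
\end{Definition}

Reduced objects are simple, and a reduced braided fusion 2-category is the same as a braided strongly fusion 2-category.

\subsection{Wrapping Defects on Spheres}

We write whiskering by juxtaposition.

\begin{Lemma}\label{lem:sphere}
Let $\bV$ be a locally separable $n$-category, let $f:a\to b$ be a 1-morphism, and let $1\leq j\leq n-1$. There is a morphism $u_j:\one\to S_j$ in $\Omega^j_a$ with the following property. For every 1-morphism $h$ with target $a$ and every object $Q$ of $\Omega^{j-1}_h$, there is an equivalence
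\[
\Hom(Q,S_jh)\simeq\Hom(fQ,\one)
\]
under which composition with $u_jh$ becomes the whiskering functor $\Hom(Q,\one)\to\Hom(fQ,\one)$.
\end{Lemma}

\begin{proof}
For $j=1$, take $S_1=f^Rf$ and let $u_1$ be the unit. The claim is then the adjunction $\Hom(Q,f^Rfh)\simeq\Hom(fQ,fh)$.

Suppose that $u_j$ has been constructed and that $j<n-1$. Put $S_{j+1}=u_j^Ru_j$, and let $u_{j+1}$ be the unit. By the inductive hypothesis with $Q=\one$, the whiskering functor $\Omega^j_h\to\Omega^j_{fh}$ is identified with the functor $\Hom(\one,\one)\to\Hom(\one,S_jh)$ of composition with $u_jh$. Whiskering by $h$ preserves adjunctions. For $Q'\in\Omega^j_h$, we therefore have
\[
\Hom(fQ',\one)\simeq\Hom(u_jh\circ Q',u_jh)\simeq\Hom(Q',S_{j+1}h).
\]
Under this equivalence, the map from $\Hom(Q',\one)$ is composition with the unit $u_{j+1}h$.
\end{proof}

Physically, $S_j$ is the defect $f$ wrapped on a small $(j-1)$-sphere inside $a$.

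\begin{Corollary}\label{cor:simple}
Let $n\geq4$, and let $f:a\to b$ and $h:a'\to a$ be 1-morphisms of a locally separable $n$-category.
\begin{enumerate}
\item If $a$ is reduced and $f$ and $h$ are simple, then $fh$ is simple.
\item If $\Omega^{n-2}_a$ is connected and $\Omega^{n-1}_a\to\Omega^{n-2}_f$ is an equivalence, then $\Omega^{n-2}_h\to\Omega^{n-2}_{fh}$ is an equivalence.
\end{enumerate}
\end{Corollary}

\begin{proof}
For the first part, note that $\Omega^{n-2}_f$ is a braided fusion 1-category and that $\Omega^{n-1}_a\to\Omega^{n-2}_f$ is a braided functor, because $n-2\geq2$. A braided functor from $\Vect$ or $\sVect$ to a braided fusion 1-category is fully faithful, as an invertible object with self-braiding $-1$ is not the unit. By Lemma \ref{lem:sphere} applied to $\id_a$, composition with $u_{n-1}$ is thus a bijection $\Hom(Q,\one)\to\Hom(Q,S_{n-1})$ for every $Q\in\Omega^{n-1}_a$. So $u_{n-1}$ is invertible. Applying the lemma to $h$ with $Q=\one$ gives $\Omega^{n-1}_{fh}\cong\Omega^{n-1}_h=\C$.

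For the second part, the lemma applied to $\id_a$ shows that $\Hom(\one,u_{n-2})$ is an equivalence. Since $\one$ generates $\Omega^{n-2}_a$, the morphism $u_{n-2}$ is an equivalence. Now apply the lemma to $h$ with $Q=\one$.
\end{proof}

\subsection{Gauging Line Operators}

Let $X$ be a connected finite groupoid with fundamental group $K$. We use the same letter for a functor on $X$ and for its value at a base point, and we write $(-)^K$ for homotopy fixed points. Put $\bR_X=\Fun(X^{op},\V{n})$. This category contains the constant functor $\one$ and receives the linearized Yoneda embedding $r:X\to\bR_X$, whose value is the regular representation. Summation defines a cone $p:r\to\one$. The next lemma is well known, and we include its short proof.

\begin{Lemma}\label{lem:rep}
Let $n\geq2$.
\begin{enumerate}
\item The $n$-category $\bR_X$ is separable and connected. It is the Cauchy completion of the linearization of $X$, and it is also $\Sigma^{n-1}\Rep(X)$ with base object $\one$.
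\item Let $\bV$ be a locally separable $n$-category. Every functor $y:X\to\bV$ has a colimit $p:y\to\int_Xy$, which is preserved by all functors to locally separable $n$-categories. The morphism $p$ extends to a condensation, $p^R$ exhibits $\int_Xy$ as the limit of $y$, and
\begin{equation}\label{eq:pRp}
p^Rp\simeq\bigoplus_{k\in K}y(k),
\end{equation}
with unit the inclusion of the summand $\id_y$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We first show that $p:r\to\one$ extends to a condensation for every $n\geq1$. For $n=1$ this is Maschke's theorem. For $n\geq2$, the right adjoint $p^R$ is the diagonal, and the counit $pp^R\to\id$ is the morphism $p$ for $\End(\one)=\Fun(X^{op},\V{(n-1)})$. The claim follows by induction.

Hence the identity functor of $\bR_X$ is a condensate of $r\otimes-$, which is restriction to the base point followed by induction. So $\bR_X$ is a condensate of $\V{n}$, and it is generated by the simple object $r$. This shows that it is separable and connected, and that it is the Cauchy completion of the linearization of $X$. Connectedness gives $\bR_X=\Sigma\End(\one)$, and we iterate this to finish the first part.

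The assertions of the second part hold for $y=r$. Indeed, $\Hom(r,M)$ is the value of $M$ at the base point, and $\Hom(M,r)$ is its opposite, while $\Hom(\one,M)$ and $\Hom(M,\one)$ are the respective limits over $X$. Formula \eqref{eq:pRp} is the composite of the sum and the diagonal. In general, extend $y$ to $\Phi:\bR_X\to\bV$ and put $\int_Xy=\Phi(\one)$. The functors $\Hom(v,\Phi(-))$ and $\Hom(\Phi(-),v)$ have adjoints by (F2), so $\Phi$ preserves limits and colimits.
\end{proof}

\begin{Lemma}\label{lem:loops}
Let $x=\int_Xy$. Then $\Omega^j_x\simeq(\Omega^{j-1}_p)^K$ for $j\geq1$. For $j\geq3$, there is an $E_{j-1}$-monoidal equivalence $\Omega^j_x\simeq(\Omega^j_y)^K$, natural in $\bV$.
\end{Lemma}

\begin{proof}
Since $x$ is a colimit, $\End(x)\simeq\Hom(y,x)^K$, with $\id_x$ corresponding to $p$. Taking loops commutes with limits, which gives the first claim. Since $p$ is a cone, composition with $p$ is a $K$-equivariant functor $\End(y)\to\Hom(y,x)$ sending $\id_y$ to $p$. By \eqref{eq:pRp}, the induced functor
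\[
\Omega^2_y\longrightarrow\Omega^1_p\simeq\Hom(\id_y,p^Rp)
\]
is the inclusion of a direct summand. Hence $\Omega^j_y\to\Omega^{j-1}_p$ is an equivalence for $j\geq3$.
\end{proof}

\begin{Theorem}\label{thm:gauging}
Let $\bV$ be a locally separable $n$-category with $n\geq4$. If $y:X\to\bV$ has simple values, then $\int_Xy$ is simple and its lines contain $\Rep(X)$. The assignment $(X,y)\mapsto\int_Xy$ is an equivalence
\[
\left\{\begin{array}{c}\text{connected finite groupoids $X$}\\ \text{with a map $y:X\to\bV^{\red}$}\end{array}\right\}
\ \simeq\ \{\text{simple objects of $\bV$}\}.
\]
\end{Theorem}

\begin{proof}
By (F1) and the two descriptions of $\bR_X$, the space of all functors $y:X\to\bV$ is equivalent to the space of pairs $(x,\iota)$, where $x$ is an object and $\iota:\Rep(X)\to\Omega^{n-1}_x$ is a symmetric functor. Here $x=\int_Xy$, and the equivalence is natural in $X$.

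As $n-1\geq3$, Lemma \ref{lem:loops} gives a braided equivalence $\Omega^{n-1}_x\simeq(\Omega^{n-1}_y)^K$. By naturality with respect to $\Phi:\bR_X\to\bV$, it identifies $\iota$ with the equivariantization of the unit functor $\Vect\to\Omega^{n-1}_y$. Consequently
\[
\Hom(\iota W,\one)=\Hom_K(W,\Omega^n_y)
\]
for every representation $W$ of $K$. Thus $y$ is simple if and only if $\iota$ is fully faithful, and in that case $x$ is simple.

Suppose that this holds. The forgetful functor $(\Omega^{n-1}_y)^K\to\Omega^{n-1}_y$ is symmetric, so $(\Omega^{n-1}_x)_+=((\Omega^{n-1}_y)_+)^K$ by (F5). Therefore $y$ is reduced if and only if $\iota$ is an equivalence onto $(\Omega^{n-1}_x)_+$. For a given simple object $x$, the space of pairs $(X,\iota)$ with this property is contractible, again by (F5).
\end{proof}

\subsection{Rigidity and Separability}

\begin{Theorem}\label{thm:rigid}
Let $n\geq3$, and let $\sC$ be a rigid monoidal separable $n$-category with simple unit. Then $\Sigma\sC$ is separable.
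\end{Theorem}

\begin{proof}
By (F4), Theorem \ref{thm:gauging} applies to $\bM=\Sigma\sC$. The base object is a condensate of a reduced object $y$, so $\bM=\Sigma\End(y)$. We may therefore assume that $\sC$ is reduced. By Corollary \ref{cor:simple}, the tensor product of two simple objects of $\sC$ is simple. Simple objects in the same component are condensates of each other, so the tensor product descends to $G=\pi_0\sC$. This makes $G$ a finite group, with inverses given by duals.

The base object defines a functor $\V{(n+1)}\to\bM$. The counit of its adjunction with $\Hom(y,-)$ is the multiplication $m:\sC\boxtimes\sC\to\sC$, viewed as a bimodule functor. By (F2), it suffices to extend $m$ to a condensation of bimodules. As $\sC$ is rigid, $m^R$ is a bimodule functor. The counit $\epsilon_1:mm^R\to\one$ is thus a morphism of $\cZ(\sC)$. The bar resolution gives
\[
\cZ(\sC)\simeq\lim_{[k]\in\Delta}\Fun(\sC^{\boxtimes k},\sC),
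\]
with unit given by the $k$-fold products $\mu_k$. Every term has adjoints, and hence so does the limit. We can therefore define inductively counits $\epsilon_{j+1}:\epsilon_j\epsilon_j^R\to\one$ in $\Omega^j\cZ(\sC)$. Their images in $\sC$ are non-zero, by the triangle identities. It remains to find a section of the last one, which is a morphism $\epsilon_n:I\to\one$ in the 1-category
\[
\Omega^{n-1}\cZ(\sC)=\lim_{[k]}\cE^k,\qquad \cE^k=\Omega^{n-1}_{\mu_k}.
\]

The category $\sC^{\boxtimes k}$ is the sum of the products of components $\sC_{g_1}\boxtimes\dots\boxtimes\sC_{g_k}$. Each of these is generated by one object, which $\mu_k$ sends to a simple object. The restriction of $\mu_k$ to each summand is therefore simple. So $\cE^k$ is a product of braided fusion 1-categories indexed by $G^k$, and the cofaces act on the indices as in the bar construction of $G$. Each functor from $\cE^0$ to a factor of $\cE^k$ is fully faithful, since $\cE^0$ is $\Vect$ or $\sVect$.

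Let $I^k\in\cE^k$ be the components of $I$, and put $W=\Hom(\one,I^0)$. By the above, the two cofaces identify $W$ with the $g$-th factor of $\Hom(\one,I^1)$ in two ways. Their ratio defines an action of $G$ on $W$, by the cosimplicial identities, and $\Hom(\one,I)=W^G$. The morphism $\epsilon_n$ induces a $G$-invariant functional on $W$, which is non-zero because $\cE^0$ is semisimple. By averaging, it takes the value $1$ on an invariant vector. This vector is the required section.
\end{proof}

\begin{Remark}
In \cite{BDSY}, fusion $n$-categories are defined inductively as rigid monoidal finite semisimple $n$-categories with simple unit. This agrees with the separable definition for $n\leq2$ by \cite{ENO,D}. A finite semisimple $n$-category is a finite sum of suspensions of fusion $(n-1)$-categories. So Theorem \ref{thm:rigid} shows, by induction, that the two definitions agree for all $n$. By (F4), it also shows that $\Sigma\fB$ is a fusion $n$-category whenever $\fB$ is a braided fusion $(n-1)$-category and $n\geq3$.
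\end{Remark}

\section{The Classification}\label{sec:classification}

Throughout this section $n\geq3$. We will apply Theorem \ref{thm:gauging} twice: to the Morita class $\bM$, which is an object of $\V{(n+2)}$, and to the base object of $\bM$.

\subsection{Reduced Morita Classes}

Let $\sM_n=\V{(n+2)}^{\red}$. The lines of the object $\Sigma\sC$ of $\V{(n+2)}$ form the category $\Omega^{n-1}\cZ(\sC)$. Physically, $\sM_n$ is thus the space of SymTFTs without bosonic lines.

\begin{Proposition}\label{prop:connected}
If $\bN\in\sM_n$ and $y,y'$ are simple objects of $\bN$, then $\Hom(y',y)$ is connected.
\end{Proposition}

\begin{proof}
View $y$ and $y'$ as 1-morphisms from the unit to $\bN$ in $\V{(n+2)}$. They are simple, and so is $y'^R=\Hom(y',-)$, by taking mates. By Corollary \ref{cor:simple}, the composite $y'^Ry=\Hom(y',y)$ is a simple object of $\V{(n+1)}$.
\end{proof}

\begin{Proposition}\label{prop:cover}
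Let $Y$ be a connected finite groupoid with fundamental group $G$, and let $\bN:Y\to\sM_n$ be a map. Write $P:\bN\to\bM=\int_Y\bN$ for the colimit. Then
\begin{equation}\label{eq:graded}
\Hom(Py',Py)\simeq\bigoplus_{g\in G}\Hom(y',gy),
\end{equation}
and $P$ induces an equivalence of spaces $\colim_Y\bN^{\red}\simeq\bM^{\red}$.
\end{Proposition}

\begin{proof}
Formula \eqref{eq:graded} follows from \eqref{eq:pRp}. The summand of degree $g$ is embedded by applying $P$ and using the equivalence $Pg\simeq P$ provided by the cone. In particular, degrees multiply under composition. It follows that $\Omega^j_{Py}\simeq\Omega^j_y$ for $j\geq2$, so $Py$ is reduced if and only if $y$ is.

An equivalence $Py'\to Py$ between reduced objects is a simple object of \eqref{eq:graded}, so it is homogeneous, and so is its inverse. As $P$ is fully faithful on $\Hom$-categories, it comes from an equivalence $y'\to gy$. The space of equivalences from $Py'$ to $Py$ is therefore the disjoint union over $g$ of the spaces of equivalences from $y'$ to $gy$. This is the path space in $\colim_Y\bN^{\red}$, so our map is an inclusion of components.

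Finally, let $x\in\bM$ be reduced. The functor $P^R$ identifies $\bM$ with $\bN^G$. Decompose $P^Rx=\bigoplus_{i\in I}y_i$ into simple objects. Then $G$ acts on $I$, and
\[
\Omega^n_x\simeq\Big(\prod_{i\in I}\Omega^n_{y_i}\Big)^G.
\]
As $x$ is simple, the action is transitive. If $H$ is the stabilizer of an element $i$, then $\Omega^n_x\simeq(\Omega^n_{y_i})^H$ contains $\Rep(H)$. As $x$ is reduced, $H$ is trivial. The inclusion of $y_i$ has a mate $Py_i\to x$, whose image under $P^R$ is the equivalence $\bigoplus_ggy_i\to P^Rx$. Since $P^R$ is conservative, $x\simeq Py_i$.
\end{proof}

Let $\sB_n$ be the space of reduced braided fusion $(n-1)$-categories.

\begin{Proposition}\label{prop:pairs}
The assignment $\fB\mapsto\Sigma^2\fB$ identifies $\sB_n$ with the space of pairs $(\bN,y)$, where $\bN\in\sM_n$ and $y\in\bN^{\red}$. The map $\Sigma^2:\sB_n\to\sM_n$ is surjective on components. On the component of $\fB$, it is the map $\rB\Aut^{br}(\fB)\to\rB\BrPic(\Sigma\fB)$.
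\end{Proposition}

\begin{proof}
By Theorem \ref{thm:rigid}, $\sB_n$ is the space of connected reduced fusion $n$-categories. This is the space of pairs $(\bM,x)$ with $\bM$ simple, $x$ reduced and $\End(x)$ connected. We must show that, for $x$ reduced, $\End(x)$ is connected if and only if $\bM$ is reduced.

If $\bM$ is reduced, this is Proposition \ref{prop:connected}. Conversely, write $\bM=\int_Y\bN$ as in Theorem \ref{thm:gauging}, and $x=Py$ as in Proposition \ref{prop:cover}. All the summands of $\End(x)$ in \eqref{eq:graded} are non-zero. So if $\End(x)$ is connected, then $G$ is trivial and $\bM=\bN$.

Every $\bN\in\sM_n$ has a simple object, hence a reduced one by Theorem \ref{thm:gauging}. This gives surjectivity. The last claim follows from (F4).
\end{proof}

\subsection{Duality Squares}

\begin{Definition}
A \emph{duality square} is a commutative square of unpointed spaces
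\begin{equation}\label{eq:square}
\begin{tikzcd}
X\arrow[r,"\rho"]\arrow[d] & \sB_n\arrow[d,"\Sigma^2"]\\
Y\arrow[r,"c"] & \sM_n
\end{tikzcd}
\end{equation}
in which $X$ and $Y$ are connected finite groupoids. The right column is fixed, and everything else, including the homotopy, is part of the data.
\end{Definition}

\begin{Theorem}\label{thm:main}
For every $n\geq3$, the space of fusion $n$-categories is equivalent to the space of duality squares.
\end{Theorem}

\begin{proof}
Fusion $n$-categories are pairs $(\bM,x)$ of a simple object of $\V{(n+2)}$ and a simple object of $\bM$. By Theorem \ref{thm:gauging} for $\V{(n+2)}$, the space of such $\bM$ is the space of maps $c:Y\to\sM_n$ with $Y$ a connected finite groupoid. By the same theorem for the $(n+1)$-category $\bM$, the space of simple objects of $\bM$ is the space of maps $X\to\bM^{\red}$ with $X$ a connected finite groupoid. Propositions \ref{prop:cover} and \ref{prop:pairs} give
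\[
\bM^{\red}\simeq\colim_Y\bN^{\red}\simeq Y\times_{\sM_n}\sB_n,
\]
naturally in $c$. A map from $X$ to this fiber product is a completion of $c$ to a square \eqref{eq:square}.
\end{proof}

Choosing a base point of $X$ turns \eqref{eq:square} into \eqref{eq:introsquare}, with $K=\pi_1X$ and $G=\pi_1Y$. We keep the notation of the proof: $\bN$ is the local system $c$, the map $\rho$ gives a reduced object $y$ of $\bN$ with $\Omega^2_y=\fB$, and $\sC=\End(x)$ with $x=\int_XPy$. For a disconnected finite groupoid, $\int$ denotes the sum over its components.

\begin{Lemma}\label{lem:hom}
Let $x=\int_XPy$ and $x'=\int_{X'}Py'$ be two simple objects of $\bM$, presented as above. Then
\[
\Hom(x',x)\simeq\int_{X'\times_YX}\Hom(y',y),
\]
and each component of $X'\times_YX$ contributes one connected summand.
\end{Lemma}

\begin{proof}
View $x'$ as a colimit and $x$ as a limit. Then $\Hom(x',x)$ is the limit of $\Hom(Py',Py)$ over $X'\times X$. The canonical decomposition \eqref{eq:graded} expresses this local system as the product of the categories $\Hom(y',y)$ along the fibers of $X'\times_YX\to X'\times X$. This proves the formula. The last claim follows from Proposition \ref{prop:connected} and the first assertion of Theorem \ref{thm:gauging}, applied to $\V{(n+1)}$.
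\end{proof}

\begin{Corollary}\label{cor:dictionary}
Let $\sC$ be the fusion $n$-category attached to a duality square.
\begin{enumerate}
\item The category $\sD=\End(Py)$ is a faithfully $G$-graded extension of $\Sigma\fB$ with connected graded pieces, and $\sC$ is obtained from $\sD$ by gauging $K$.
\item The lines of $\sC$ form $(\Omega^{n-2}\fB)^K$, and $\pi_0\sC$ is the set of double cosets of the image of $K$ in $G$.
\item Two fusion $n$-categories are Morita equivalent if and only if their maps $c:Y\to\sM_n$ are equivalent. The indecomposable separable $\sC$-module $n$-categories correspond to the completions of $c$ to a duality square.
\item As an $n$-category, $\cZ(\sC)\simeq\big(\bigoplus_{g\in G}\Hom(\id_\bN,g)\big)^G$.
\end{enumerate}
\end{Corollary}

\begin{proof}
The grading of $\sD$ is given by \eqref{eq:graded}, and its pieces are connected by Proposition \ref{prop:connected}. The map $X\to\bM^{\red}$ is a monoidal functor $K\to\sD$, and gauging this functor means passing from $\End(Py)$ to $\End(\int_XPy)$. The second part follows from Lemmas \ref{lem:loops} and \ref{lem:hom}. The third restates the two steps of the proof of Theorem \ref{thm:main}, as separable modules are objects of $\bM$. The last is Lemma \ref{lem:loops} with $j=2$, applied to $\bM=\int_Y\bN$, together with \eqref{eq:pRp}.
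\end{proof}

The last formula is the higher analogue of the main result of \cite{GNN}, at the level of underlying categories. Theorem \ref{thm:A} is the case $n=3$ of what we have proved.

\begin{proof}[Proof of Theorem \ref{thm:B}]
The first assertion is Theorem \ref{thm:rigid}. For the second, take the reduced category $\sD$ of Corollary \ref{cor:dictionary}. Each $\Omega^k\sD$ is again reduced. If $k\leq n-3$, its duality square has $K$ trivial, so it is a graded extension of its identity component $\Sigma\Omega^{k+1}\sD$. For $k=n-2$, this is the theorem of \cite{JFY1} that the simple objects of a strongly fusion 2-category are invertible.
\end{proof}

\begin{Example}
Let $n=3$. The Tambara--Yamagami 3-categories of \cite{BDSY} and their extended versions have $K=1$, $\fB=\V{2}(A)$ and $G=\Z/2$ or $\Z/4$. The connected fusion 3-categories are those for which $K\to G$ is onto. If $G=1$ and $\fB=\V{2}$, then the homotopy in the square provides a class in $H^4(K;\C^\times)$, and we obtain the category of defects of a (3+1)d Dijkgraaf--Witten theory.
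\end{Example}

\subsection{The Brauer--Picard Spaces}\label{sec:BrPic}

From now on $n=3$, and we describe the spaces in the right column of a duality square. For $\fB=\V{2}(A)$, the results of this subsection are found in \cite{BDSY}; see also \cite{IWFS} for computations of the Brauer--Picard group.

Let $\bN\in\sM_3$ have category of lines $\cE$. Put $\bU=\Sigma^3\cE$ and $\bV=\Sigma\bU$. By (F1) and (F2), $\bV$ is the category of $\bU$-modules in $\V{5}$, with forgetful functor $\Hom(\one,-)$. The $\bU$-module structures on $\bN$ are the symmetric functors from $\cE$ to the lines of $\bN$, and all such functors are equivalences. We use the tautological one to view $\bN$ as an object of $\bV$, and we write $\bE=\End_\bV(\bN)$.

\begin{Proposition}\label{prop:brpic}
We have $\bE\simeq\Sigma^2\fS$ for a sylleptic strongly fusion 2-category $\fS$ with $\Omega\fS=\cE$. There are fiber sequences
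\[
\bE^\times\to\Aut(\bN)\to\Aut^{br}(\cE),\qquad
\Omega\Aut(\bV)\to\bE^\times\to\Aut^{syl}(\fS).
\]
\end{Proposition}

\begin{proof}
By Proposition \ref{prop:pairs}, $\bU\in\sM_3$ and $\bV\in\sM_4$. The object $\bN$ of $\bV$ is simple, so $\bE$ is connected by Proposition \ref{prop:connected}. Write $\bN=\int_X\bN'$ with $\bN'\in\bV^{\red}$. The underlying category $\Hom(\one,\bN')$ is connected, by the same proposition. So the lines of $\bN$ in $\V{5}$ contain $\Rep(X)$, and $X$ is trivial. Thus $\bN$ is reduced in $\bV$. Its category of lines in $\bV$ receives a symmetric functor from $\cE$ and has one to $\cE$, so it is $\cE$.

Now apply the second part of Corollary \ref{cor:simple} in $\Sigma\bV$, with $f=\bN$ and $h$ the dual $\bN^\vee$. The hypotheses hold because $\Omega^3\bV=\Sigma\cE$ is connected. We find that $\bN\otimes\bN^\vee$ is reduced in $\bV$. The coevaluation $\eta:\one\to\bN\otimes\bN^\vee$ corresponds to $\id_\bN$, so it is simple. By the first part of the corollary, $\eta^R\eta$ is a simple object of $\End_\bV(\one)=\bU$. Therefore
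\[
\Omega\bE\simeq\End(\eta)\simeq\Hom_\bU(\one,\eta^R\eta)
\]
is connected, by Proposition \ref{prop:connected}. Hence $\bE=\Sigma^2\fS$ with $\fS=\Omega^2\bE$.

The first fiber sequence comes from the description of the module structures given above. For the second, note that $\bV=\Sigma\bE=\Sigma^3\fS$. The automorphisms of $\bV$ fixing the object $\bN$ thus form $\Aut^{syl}(\fS)$, and we take the fiber sequence of the action of $\Aut(\bV)$ on the space of objects.
\end{proof}

For $\cE=\Vect$, the first sequence says that $\Aut(\bN)=\bE^\times$, and $\Omega\Aut(\bV)=\V{4}^\times$. The only non-trivial homotopy groups of this space are $\pi_0=\Witt$ and $\pi_4=\C^\times$ \cite{BJSS,D}. For $\cE=\sVect$, we have $\Aut^{br}(\cE)=\rB\Z/2$, and the super Witt group $\Inv(\bU)$ of \cite{DNO} takes the place of $\Witt$.

We make the bosonic case explicit. A bosonic strongly fusion 2-category is the linearization of its space of invertible objects \cite{JFY1}. So, for $k\geq2$, the space of $E_k$-monoidal ones is the space of finite abelian groups $A$ with a pointed map $K(A,k)\to K(\C^\times,k+3)$. Let $Q(A)=H^4(K(A,2);\C^\times)$ be the group of quadratic forms on $A$.

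\begin{Corollary}\label{cor:bosonic}
Let $\fB=\V{2}^b(A)$. Then $\cZ(\Sigma\fB)=\Sigma\fS$ with $\fS=\V{2}^\sigma(\Lambda)$, where $\Lambda$ is an extension of $A$ by $\widehat A$ and $\sigma\in H^6(K(\Lambda,3);\C^\times)$. The higher homotopy groups are as follows.
\[
\begin{array}{|c|c|c|c|c|}\hline
&\pi_1&\pi_2&\pi_3&\pi_4\\ \hline
\Aut^{br}(\fB)&0&\widehat A\rule{0pt}{2.6ex}&0&0\\ \hline
\BrPic(\Sigma\fB)&0&\Lambda&0&\C^\times\\ \hline
\end{array}
\]
The group $\pi_0\Aut^{br}(\fB)$ is an extension of $\mathrm{Aut}(A,b)$ by $Q(A)$. The group $\pi_0\BrPic(\Sigma\fB)$ contains $\Witt$ as a central subgroup, and the quotient embeds in an extension of $\mathrm{Aut}(\Lambda,\sigma)$ by $\Hom(\Lambda,\Z/2)$.
\end{Corollary}

\begin{proof}
The lines of $\bN=\Sigma^2\fB$ have a symmetric functor to $\Omega\fB=\Vect$, so $\cE=\Vect$ and Proposition \ref{prop:brpic} gives the center. The automorphisms of $\fB$ inducing the identity of $A$ have homotopy groups $\pi_i=\widetilde H^{4-i}(K(A,2);\C^\times)$, that is, $Q(A)$, $0$ and $\widehat A$. For $\fS$ they are $\pi_i=\widetilde H^{5-i}(K(\Lambda,3);\C^\times)$, that is, $\Hom(\Lambda,\Z/2)$, $0$ and $\widehat\Lambda$. The second fiber sequence of Proposition \ref{prop:brpic} now gives $\pi_0$ and $\pi_1$ of $\BrPic(\Sigma\fB)$, and the higher groups are read off from $\bE=\Sigma^2\fS$. A Witt class $w$ acts on $\bN$ by $w\boxtimes-$, which commutes with every functor.

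It remains to identify $\Lambda$. For any $z\in\bN^{\red}$, with $\fB_z=\Omega^2_z$, the fibration $\bN^{\red}\to\sB_3\to\sM_3$ gives an exact sequence
\begin{equation}\label{eq:les}
\Inv(\Omega\fB_z)\to\pi_2\Aut^{br}(\fB_z)\to\Lambda\to\Inv(\fB_z)\to\pi_1\Aut^{br}(\fB_z).
\end{equation}
For $\fB_z=\fB$, this reads $0\to\widehat A\to\Lambda\to A\to0$.
\end{proof}

We write $L(z)\subseteq\Lambda$ for the image of the second map in \eqref{eq:les}. Physically, $\Lambda$ is the group of surface operators of the bulk, and $L(z)$ consists of those that can end on the boundary $z$. By construction, $L(gz)=gL(z)$ for every automorphism $g$ of $\bN$.

\section{Anomalies and Intrinsic Non-Invertibility}\label{sec:anomalies}

\subsection{Fiber Functors}

For a finite abelian group $A$, put $\bN_A=\Sigma^2\V{2}(A)=\Sigma\V{3}(A[1])$, with base object $y_A$. Forgetting the grading is a braided functor $\V{2}(A)\to\V{2}$. It induces a functor $\bN_A\to\V{4}$, and we write $y'_A$ for the representing object. Thus $\Hom(y'_A,y_A)\simeq\V{3}$.

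\begin{Theorem}\label{thm:fiber}
The object $y_A'$ is reduced. The space of fusion 3-categories equipped with a fiber functor is equivalent to the space of the following data:
\begin{enumerate}
\item a finite group $G$ and two subgroups $K,K'$ such that the product map $K\times K'\to G$ is bijective;
\item a finite abelian group $A$ and a pointed map $c:\rB G\to\rB\Aut(\bN_A)$;
\item a pointed lift of $c|_{\rB K}$ to $\rB\Aut(\bN_A,y_A)$, and a pointed lift of $c|_{\rB K'}$ to $\rB\Aut(\bN_A,y'_A)$.
\end{enumerate}
The duality square of the underlying fusion 3-category is given by $c$ and the first lift.
\end{Theorem}

\begin{proof}
By (F1) and (F2), a fiber functor on $\End(x)$ is an object $x'\in\bM$ with an equivalence $\Hom(x',x)\simeq\V{3}$. As $\bM$ is connected, $x'$ is simple. By the proof of Theorem \ref{thm:main}, triples $(\bM,x,x')$ of simple objects correspond to pairs of duality squares with the same bottom row. Write $X\to Y\leftarrow X'$ for their left columns, and $T=X'\times_YX$.

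By Lemma \ref{lem:hom}, $\Hom(x',x)$ is connected only if $T$ is connected. In that case its lines, as an object of $\V{4}$, contain $\Rep(T)$ by Theorem \ref{thm:gauging}. The object $\V{3}$ is simple and has no non-trivial lines. So an equivalence $\Hom(x',x)\simeq\V{3}$ exists only if $T$ is contractible, and it is then the same as an equivalence $\Hom(y',y)\simeq\V{3}$ at the point of $T$.

This point gives compatible base points of $X$, $X'$ and $Y$, with fundamental groups $K$, $K'$ and $G$. The groupoid $T$ is the action groupoid of $K'\times K$ acting on $G$ by left and right translation. It is contractible if and only if the action is free and transitive, which is the first condition.

It remains to identify the space of quadruples consisting of $\bN\in\sM_3$, two reduced objects $y,y'$, and an equivalence $\Hom(y',y)\simeq\V{3}$. The argument above, with $X$ and $Y$ trivial, shows that $y'$ is automatically reduced. In particular $y'_A$ is reduced. By Proposition \ref{prop:pairs} and (F1), a quadruple is therefore a braided strongly fusion 2-category $\fB$ with a braided functor to $\V{2}$. Such a functor forces $\Omega\fB=\Vect$, and it amounts to a null-homotopy of the classifying map $K(A,2)\to K(\C^\times,5)$. The space of quadruples is thus the groupoid of finite abelian groups, with $A$ corresponding to $(\bN_A,y_A,y'_A)$.
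\end{proof}

Together with the next lemma, this proves Theorem \ref{thm:C}.

\begin{Lemma}\label{lem:transverse}
We have $\Lambda=L(y_A)\oplus L(y'_A)$ and $\Omega^2_{y'_A}\simeq\V{2}(\widehat A)$.
\end{Lemma}

\begin{proof}
Taking adjoints gives $\Hom(y_A,y'_A)\simeq\V{3}$. So the roles of the two objects can be exchanged, and $\Omega^2_{y'_A}\simeq\V{2}(A')$ for some $A'$. By \eqref{eq:les}, we have $|A'|^2=|\Lambda|=|A|^2$, $|L(y'_A)|=|A'|$ and $\Lambda/L(y'_A)\cong A'$. It is therefore enough to show that the two subgroups intersect trivially.

Consider the map from $\mathscr P=\sB_3\times_{\sM_3}\sB_3$ to the space of objects of $\V{4}$ that sends $(\bN,y,y')$ to $\Hom(y',y)$. We have just seen that its fiber over $\V{3}$ is a 1-type, and $\pi_3$ of the base at $\V{3}$ is $\Inv(\Vect)=0$. So $\pi_3\mathscr P=0$ at $(\bN_A,y_A,y'_A)$. By the Mayer--Vietoris sequence of the fiber product, the map $\pi_3\sB_3\oplus\pi_3\sB_3\to\pi_3\sM_3=\Lambda$ is injective.
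\end{proof}

For duality defects, that is for $K=1$, the factorization forces $K'=G$. A fiber functor on a $G$-graded extension of $\V{3}(A[1])$ is thus the same as a homotopy $G$-fixed point $y'$ of $\bN_A^{\red}$ together with an equivalence $\Hom(y',y_A)\simeq\V{3}$.

\subsection{Intrinsic Non-Invertibility}

The following term is borrowed from \cite{KZZ}.

\begin{Definition}
A fusion 3-category is \emph{intrinsically non-invertible} if it is not Morita equivalent to a fusion 3-category in which every connected component contains an invertible object.
\end{Definition}

Such a category is not Morita equivalent to a connected one. Nor is it group-theoretical, that is, Morita equivalent to a twisted linearization of a finite higher group.

\begin{Proposition}\label{prop:intrinsic}
A fusion 3-category with Morita class $\int_{\rB G}\bN$, where $\bN\in\sM_3$, is intrinsically non-invertible if and only if $G$ has no fixed point on $\pi_0(\bN^{\red})$.
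\end{Proposition}

\begin{proof}
By \eqref{eq:graded}, an invertible object of degree $g$ in $\End(Py)$ is an equivalence $y\simeq gy$. So if $G$ fixes the class of $y$, every component of $\End(Py)$ contains an invertible object.

Conversely, suppose that $x$ is simple and that every component of $\End(x)$ contains an invertible object. Write $x=\int_XPy$, with cone $p:Py\to x$. It suffices to show that every simple $f\in\End(Py)$ is connected to an invertible object. By \eqref{eq:pRp}, $f$ is a summand of $p^R(pfp^R)p$, so $pfp^R\neq0$. Hence there is a non-zero morphism $pfp^R\to\phi$ with $\phi$ invertible. By Theorem \ref{thm:gauging}, the automorphism $\phi$ of $x$ is induced by an automorphism of the pair $(X,Py)$. As $X$ is connected, it follows that $\phi p\simeq p\psi$ for an automorphism $\psi$ of $Py$. By adjunction we obtain a non-zero morphism $f\to p^Rp\psi$, and the target is a sum of invertible objects by \eqref{eq:pRp}.
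\end{proof}

In particular, an anomaly-free fusion 3-category with $K=1$ is never intrinsically non-invertible, as predicted in \cite{PR}.

Now take $\bN=\bN_A$. By \cite[Proposition 4.1.1]{BDSY}, we have $\Lambda\cong A\oplus\widehat A$, and the $k$-invariant of $\rB\Aut(\bN_A)$ connecting $\pi_3=\Lambda$ to $\pi_5=\C^\times$ corresponds to the canonical alternating form. The Whitehead product $\Lambda\times\Lambda\to\C^\times$ is therefore a non-degenerate alternating form, and we obtain a homomorphism
\begin{equation}\label{eq:toSp}
\pi_0\Aut(\bN_A)\longrightarrow Sp(\Lambda).
\end{equation}
If $|A|$ is odd, its kernel is the central subgroup $\Witt$, by Corollary \ref{cor:bosonic}.

\begin{Lemma}\label{lem:lagrangian}
If $|A|$ is odd, then $L(z)$ is Lagrangian for every $z\in\bN_A^{\red}$, bosonic or fermionic. Consequently, if $G$ preserves no Lagrangian subgroup of $\Lambda$, then every fusion 3-category in the Morita class $\int_{\rB G}\bN_A$ is intrinsically non-invertible.
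\end{Lemma}

\begin{proof}
The subgroup $L(z)$ is the image of $\pi_3\sB_3$, and $\pi_5\sB_3=0$ because $\sB_3$ is a 3-type. By naturality of Whitehead products, $L(z)$ is isotropic.

An element of $\pi_2\Aut^{br}(\fB_z)$ is an invertible monoidal modification of the identity. It assigns a scalar to each simple object, and this scalar must be constant on components and multiplicative. So this group is the character group of $\pi_0\fB_z$. The groups $\Inv(\Omega\fB_z)$ and $\ker(\Inv(\fB_z)\to\pi_0\fB_z)$ have order at most $2$. Let $d$ be the odd part of $|\pi_0\fB_z|$. As $|\Lambda|$ is odd, \eqref{eq:les} gives $|L(z)|=d$ and $|\Lambda/L(z)|\leq d$. An isotropic subgroup with $|L(z)|^2\geq|\Lambda|$ is Lagrangian. The last claim follows from Proposition \ref{prop:intrinsic} and $L(gz)=gL(z)$.
\end{proof}

\subsection{An Anomaly-Free Example}

\begin{Lemma}\label{lem:parabolic}
Let $A=(\Z/\ell)^d$ with $\ell$ an odd prime. Then \eqref{eq:toSp} maps $\pi_0\Aut(\bN_A,y_A)$ isomorphically onto the stabilizer of $L(y_A)$, and likewise for $y_A'$.
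\end{Lemma}

\begin{proof}
By Corollary \ref{cor:bosonic}, the source has order $\ell^{d(d+1)/2}|GL_d(\F_\ell)|$, which is the order of the stabilizer. So it suffices to prove injectivity. An element of the kernel acts on $\bN_A$ by a Witt class $w$ with $w\boxtimes y_A\simeq y_A$. Applying $\Hom(y_A',-)$ shows that $w$ is trivial. The element therefore comes from $\pi_1(\bN_A^{\red},y_A)=\Inv(\V{3}(A[1]))$. This group is trivial, because a simple object of $\V{3}(A[1])$ is represented by an $A$-graded fusion 1-category, and $\Vect$ is the only Morita invertible fusion 1-category. The case of $y'_A$ follows by symmetry, as in Lemma \ref{lem:transverse}.
\end{proof}

\begin{Example}
Let $A=\Z/\ell$ with $\ell\geq7$ a prime congruent to $3$ modulo $4$. The two stabilizers generate $SL_2(\F_\ell)$, so \eqref{eq:toSp} is onto. It splits, since $SL_2(\F_\ell)$ is perfect with trivial Schur multiplier. The groups $H^4(\Z/4;\Lambda)$ and $H^6(\Z/4;\C^\times)$ vanish. So the matrix $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ lifts to a map $\rB\Z/4\to\rB\Aut(\bN_A)$, which defines an extended Tambara--Yamagami 3-category. The matrix has no eigenvector, so this category is intrinsically non-invertible, and it has no fiber functor. This confirms, for the $\Z/4$-graded categories, the expectation in \cite[Section 2.1]{BDSY} that they need not be group-theoretical.
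\end{Example}

To obtain a fiber functor without an invariant Lagrangian, we use a factorization in which both factors are non-trivial.

\begin{proof}[Proof of Theorem \ref{thm:D}]
We begin with the linear algebra. Let $\F=\F_{121}$, with conjugation $\bar v=v^{11}$, and choose $\delta\neq0$ with $\bar\delta=-\delta$. The form $\omega(v,w)=\mathrm{Tr}(\delta v\bar w)$ is symplectic over $\F_{11}$. We give $\F\oplus\F$ the form $\omega\oplus\omega$. Choose $u$ with $u\bar u=-1$, and put
\[
L=\{(v,uv):v\in\F\},\qquad L'=\{(v,\bar v):v\in\F\}.
\]
Both are Lagrangian, because $\omega(uv,uw)=-\omega(v,w)=\omega(\bar v,\bar w)$. They are transverse, because $uv=\bar v$ implies $-v\bar v=v\bar v$.

The elements of norm $1$ in $\F$ form a cyclic group of order $12$. Let $\zeta$ and $i$ be elements of order $3$ and $4$ in it. The symplectic maps $k=(\zeta,\zeta)$ and $k'=(i,\bar i)$ commute, $k$ preserves $L$, and $k'$ preserves $L'$. Let $K=\langle k\rangle$, $K'=\langle k'\rangle$ and $G=K\times K'\cong\Z/12$. The eigenvalues of $kk'$ on the two summands are $\{\zeta i,\bar\zeta\bar i\}$ and $\{\zeta\bar i,\bar\zeta i\}$. They are distinct and do not lie in $\F_{11}$. So the two summands are non-isomorphic irreducible representations of $G$, and they are the only proper non-zero invariant subspaces. Neither is isotropic, so $G$ preserves no Lagrangian.

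Let $A=(\Z/11)^2$. By Lemmas \ref{lem:transverse} and \ref{lem:lagrangian}, we can identify $(\Lambda,L(y_A),L(y'_A))$ symplectically with $(\F\oplus\F,L,L')$. By Lemma \ref{lem:parabolic}, the action of $K$ lifts to a homomorphism $K\to\pi_0\Aut(\bN_A,y_A)$. By Corollary \ref{cor:bosonic}, the only obstruction to realizing it by a pointed map $\rB K\to\rB\Aut(\bN_A,y_A)$ lies in $H^4(K;\widehat A)$, which vanishes as the orders are coprime. In the same way we get a pointed map $\rB K'\to\rB\Aut(\bN_A,y'_A)$. Together they define
\[
c_0:\rB K\vee\rB K'\longrightarrow\rB\Aut(\bN_A).
\]

We claim that $c_0$ extends to $\rB G=\rB K\times\rB K'$. The commutator of the images of $k$ and $k'$ in $\pi_0\Aut(\bN_A)$ lies in the kernel of \eqref{eq:toSp}, so it is central. Its order then divides both $3$ and $4$, so it is trivial. This gives the extension on fundamental groups. By Corollary \ref{cor:bosonic}, the remaining obstructions lie in
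\[
H^4(\rB G,\rB K\vee\rB K';\Lambda)\qquad\text{and}\qquad H^6(\rB G,\rB K\vee\rB K';\C^\times).
\]
The first group vanishes because $|\Lambda|$ is prime to $12$. The second has trivial coefficients, and it vanishes because $\rB K\wedge\rB K'$ is acyclic. So the extension $c$ exists.

We now have the data of Theorem \ref{thm:fiber}, hence a fusion 3-category with a fiber functor. It is the $K$-gauging of a $G$-graded extension of $\V{3}(A[1])$ by Corollary \ref{cor:dictionary}, and it is intrinsically non-invertible by Lemma \ref{lem:lagrangian}.
\end{proof}

Physically, the example combines a duality and a triality. Each of them preserves a boundary condition, but no boundary condition without bosonic lines is preserved by both.

\section{Outlook and Challenges}\label{sec:outlook}

Theorem \ref{thm:main} reduces questions about fusion 3-categories to the obstruction theory of the map $\rB\Aut^{br}(\fB)\to\rB\BrPic(\Sigma\fB)$. We have not given formulas for the $k$-invariants of these spaces. Such formulas are needed to enumerate duality squares when the orders of $G$ and $A$ have common factors, and in the fermionic case, where we have only the fiber sequences of Proposition \ref{prop:brpic}. It would also be useful to describe the set $\pi_0(\bN^{\red})$ in general. This would turn Proposition \ref{prop:intrinsic} into a numerical criterion, and Corollary \ref{cor:dictionary} into an explicit list of the gapped phases with a given symmetry.

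For $n\geq4$, the classification is less explicit, because the space $\sB_n$ is more complicated. Theorem \ref{thm:B} shows that its points are iterated graded extensions of $\Vect$ or $\sVect$. Listing these extensions requires the Picard spaces of all the intermediate stages, and these involve higher analogues of the Witt group.

\begin{thebibliography}{99}

\bibitem{ABCGR} A.~Antinucci, F.~Benini, C.~Copetti, G.~Galati and G.~Rizi, \emph{Anomalies of non-invertible self-duality symmetries: fractionalization and gauging}, arXiv:2308.11707.

\bibitem{BBFP} T.~Bartsch, M.~Bullimore, A.~E.~V.~Ferrari and J.~Pearson, \emph{Non-invertible symmetries and higher representation theory II}, arXiv:2212.07393.

\bibitem{BDSY} L.~Bhardwaj, T.~D\'ecoppet, S.~Sch\"afer-Nameki and M.~Yu, \emph{Fusion 3-categories for duality defects}, arXiv:2408.13302.

\bibitem{BJSS} A.~Brochier, D.~Jordan, P.~Safronov and N.~Snyder, \emph{Invertible braided tensor categories}, arXiv:2003.13812.

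\bibitem{CCHLS} Y.~Choi, C.~C\'ordova, P.-S.~Hsin, H.~T.~Lam and S.-H.~Shao, \emph{Non-invertible duality defects in 3+1 dimensions}, arXiv:2111.01139.

\bibitem{CHZ} C.~C\'ordova, P.-S.~Hsin and C.~Zhang, \emph{Anomalies of non-invertible symmetries in (3+1)d}, arXiv:2308.11706.

\bibitem{DNO} A.~Davydov, D.~Nikshych and V.~Ostrik, \emph{On the structure of the Witt group of braided fusion categories}, Selecta Math.\ 19 (2013).

\bibitem{D} T.~D\'ecoppet, \emph{Drinfeld centers and Morita equivalence classes of fusion 2-categories}, arXiv:2211.04917.

\bibitem{DHJ} T.~D\'ecoppet, P.~Huston, T.~Johnson-Freyd, D.~Nikshych, D.~Penneys, J.~Plavnik, D.~Reutter and M.~Yu, \emph{The classification of fusion 2-categories}, arXiv:2411.05907.

\bibitem{DY1} T.~D\'ecoppet and M.~Yu, \emph{Fiber 2-functors and Tambara--Yamagami fusion 2-categories}, arXiv:2306.08117.

\bibitem{DY2} T.~D\'ecoppet and M.~Yu, \emph{The classification of 3+1d symmetry enriched topological order}, arXiv:2509.10603.

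\bibitem{De} P.~Deligne, \emph{Cat\'egories tensorielles}, Mosc.\ Math.\ J.\ 2 (2002).

\bibitem{DGNO} V.~Drinfeld, S.~Gelaki, D.~Nikshych and V.~Ostrik, \emph{On braided fusion categories I}, arXiv:0906.0620.

\bibitem{ENO} P.~Etingof, D.~Nikshych and V.~Ostrik, \emph{On fusion categories}, Ann.\ of Math.\ 162 (2005).

\bibitem{GJF} D.~Gaiotto and T.~Johnson-Freyd, \emph{Condensations in higher categories}, arXiv:1905.09566.

\bibitem{GNN} S.~Gelaki, D.~Naidu and D.~Nikshych, \emph{Centers of graded fusion categories}, Algebra Number Theory 3 (2009).

\bibitem{IWFS} K.~Inamura, O.~Wojdel, L.~Fidkowski and S.~Sch\"afer-Nameki, \emph{Non-invertible symmetries mixing with Witt non-trivial quantum cellular automata}, arXiv:2607.21698.

\bibitem{JF} T.~Johnson-Freyd, \emph{On the classification of topological orders}, Commun.\ Math.\ Phys.\ 393 (2022), arXiv:2003.06663.

\bibitem{JFY1} T.~Johnson-Freyd and M.~Yu, \emph{Fusion 2-categories with no line operators are grouplike}, arXiv:2010.07950.

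\bibitem{JFY2} T.~Johnson-Freyd and M.~Yu, \emph{Topological orders in (4+1)-dimensions}, arXiv:2104.04534.

\bibitem{KOZ} J.~Kaidi, K.~Ohmori and Y.~Zheng, \emph{Kramers--Wannier-like duality defects in (3+1)d gauge theories}, arXiv:2111.01141.

\bibitem{KZZ} J.~Kaidi, G.~Zafrir and Y.~Zheng, \emph{Non-invertible symmetries of $\mathcal N=4$ SYM and twisted compactification}, arXiv:2205.01104.

\bibitem{KZ} L.~Kong and H.~Zheng, \emph{Categories of quantum liquids I}, arXiv:2011.02859.

\bibitem{LKW} T.~Lan, L.~Kong and X.-G.~Wen, \emph{Classification of (3+1)D bosonic topological orders: the case when pointlike excitations are all bosons}, Phys.\ Rev.\ X 8 (2018).

\bibitem{N} D.~Nikshych, \emph{Non-group-theoretical semisimple Hopf algebras from group actions on fusion categories}, Selecta Math.\ 14 (2008).

\bibitem{PR} P.~Putrov and R.~Radhakrishnan, \emph{On the action of non-invertible symmetries on local operators in 3+1d}, arXiv:2603.03438.

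\end{thebibliography}

\end{document}
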